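# Pointwise bounds and a universal implosion rate for spherically symmetric isentropic Euler flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\gamma>1$ and $n\ge2$ we construct global spherically symmetric entropy solutions of the isentropic Euler equations on $\mathbb R^n$ that obey pointwise bounds. For arbitrary bounded data the solution can blow up only at the centre, and no faster than $|u|+\rho^\theta\lesssim r^{-\alpha}$, where $\theta=(\gamma-1)/2$ and $\alpha=(n-1)\theta/(1+\sqrt\theta)^2$. For data that merely have finite energy, the same bound holds locally for $t>0$, away from the outer edge of the gas. The local energy inequality holds across the origin. The exponent is optimal for $n=3$, $\gamma=7/5$.

## 1. Introduction

Consider
$$\partial_t\rho+\operatorname{div}(\rho\mathbf u)=0,\qquad \partial_t(\rho\mathbf u)+\operatorname{div}(\rho\mathbf u\otimes\mathbf u)+\nabla p=0\tag{1.1}$$
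in $\mathbb R^n$, with $p=\theta^2\rho^\gamma/\gamma$ and $\theta=(\gamma-1)/2>0$. We study solutions $\rho(t,r)$, $\mathbf u=u(t,r)x/r$, where $r=|x|$, and we set $u=0$ on the vacuum. Write
$$d=n-1,\quad \tilde\rho=r^d\rho,\quad c=\rho^\theta,\quad w=u+c,\quad z=u-c,\quad R=|u|+c.$$

Let $\langle\cdot\rangle$ be the average over $s\in(-1,1)$ for the probability measure proportional to $(1-s^2)^\lambda ds$, where $\lambda=\frac{1-\theta}{2\theta}$. Put $\xi=u+cs$ and $v=u+\theta cs$. The weak entropy pairs are $\eta_\psi=\rho\langle\psi(\xi)\rangle$, $q_\psi=\rho\langle v\psi(\xi)\rangle$ [LPT]. The entropy inequality of [CP] reads
$$\partial_t(r^d\eta_\psi)+\partial_r(r^dq_\psi)\le\frac{\tilde\rho}{r}S[\psi],\qquad S[\psi]=d\theta c\,\langle s(\psi-u\psi')\rangle .\tag{1.2}$$
The choices $\psi=1,\ \xi,\ \xi^2/2$ give mass, momentum and energy.

### Known results

Chen and Perepelitsa [CP] constructed global solutions for all finite-energy data when $1<\gamma\le3$; see also [LW]. Their solutions have nonincreasing total energy and satisfy (1.2) in $r>0$ for convex subquadratic $\psi$.

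Chen and Schrecker [CS] covered all $\gamma>1$. Schrecker [Sc] proved that these solutions solve (1.1) in $\mathbb R^n$, with $\rho R^3$ integrable up to the origin. Chen and Wang [CW] treated positive far-field density. There are extensions to other pressure laws and to nonlocal forces [CHLWW, CCCY]. All these results give integral bounds only. They do not say where the solution can be unbounded, or how large it can be.

Pointwise bounds including the origin are known for outgoing data, $u_0\ge\rho_0^\theta$ [Ch, HLY], for which there is no focusing. Inflow is allowed outside a solid ball [T1, HLY]. In particular, the one-sided barrier $z\ge-Kr^{-\alpha}$, with
$$\alpha=\frac{(n-1)\theta}{(1+\sqrt\theta)^2},$$
appears in [HLY, Theorem 1.1]. The accompanying bound on $w$ degenerates, at every radius, as the ball shrinks. To my knowledge, no pointwise bound was known for general data on the whole space, even away from the origin.

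### The new result

Assume that $\rho_0\ge0$, $\rho_0\not\equiv0$, and that for some $K>0$
$$\int_{\{R_0>K\}}\rho_0R_0^2\,r^d\,dr<\infty .\tag{1.3}$$
This class contains all finite-energy data, the data of finite relative energy in [CW], and all bounded data. Set
$$M(t,r)=\int_0^r\tilde\rho\,dr',\qquad M_\infty=\int_0^\infty\tilde\rho_0\,dr\in(0,\infty].$$

**Theorem 1.** Let $n\ge2$ and $\gamma>1$, and assume (1.3). Then (1.1) has a global spherically symmetric weak solution in $\mathbb R^n$ with these data and the following properties.

**(i) Bounded data.** If $R_0\le K$, then, with $C=C(n,\gamma)$,
$$|u|+\rho^\theta\le CK\Big(1+\Big(\frac{Kt}{r}\Big)^{\alpha}\Big)\qquad\text{for a.e. }t>0,\ r>0.\tag{1.4}$$

**(ii) Instantaneous regularization.** The function $M$ is continuous and $M(t,\infty)=M_\infty$. The relatively open set
$$\Omega=\{t>0,\ r\ge0:\ M(t,r)<M_\infty\}$$
contains the axis $\{t>0,r=0\}$, and $\rho=0$ a.e. outside $\Omega$. On each compact $Q\subset\Omega$,
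$$|u|+\rho^\theta\le C_Q\,r^{-\alpha}\quad\text{a.e.}$$

**(iii) Admissibility.** We have $\rho R^3\in L^1_{loc}([0,\infty)\times\mathbb R^n)$ and $\rho^{\gamma+1}\in L^1_{loc}(\{r>0\})$. Inequality (1.2) holds in $r>0$, with the initial data, for every convex $\psi$ of at most quadratic growth. With $e=\frac12\rho u^2+\frac{p}{\gamma-1}$, the local energy inequality
$$\partial_te+\operatorname{div}\big((e+p)\mathbf u\big)\le0\tag{1.5}$$
holds on $[0,\infty)\times\mathbb R^n$, including the origin and the initial data. If the initial energy is finite, the total energy is essentially nonincreasing and at most its initial value.

**Corollary 2.** For $n=3$ and $\gamma=7/5$, Theorem 1 is false with any smaller exponent in (i) or (ii).

*Proof.* Following [MRRS], Buckmaster, Cao-Labora and Gómez-Serrano [BCG, Theorem 1.2] constructed smooth solutions
$$(u,c)=(T-t)^{1/\kappa-1}(\bar u,\bar c)\big(r/(T-t)^{1/\kappa}\big)$$
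for a sequence $\kappa\uparrow1+2/(1+\sqrt5)^2=1+\alpha$. The profiles are bounded and $\bar c>0$.

Take the values of such a solution at $t=0$ as data. A solution that satisfies (1.5) and is bounded in $\{t<T,\ r\ge1\}$ coincides with the smooth one for $t<T$, by the relative entropy argument on backward cones [Da]. At $r=(T-t)^{1/\kappa}$ we then have $c=\bar c(1)r^{1-\kappa}$. ∎

Two limitations should be stated. For unbounded data of finite mass, no bound is claimed at the outer edge of the gas. Also, our solution is obtained by sending the viscosity to zero outside a ball and then shrinking the ball. Uniqueness is unknown, and we do not claim that it equals the limit in [CP].

### Method

The difficulty is to bound the wave reflected from the origin. Section 4 shows that, under an integral condition, a layer of gas has bounded Riemann invariants in its interior, so it blocks fast waves. Section 5 turns this into a dichotomy. If a very fast wave leaves the centre, there was very little mass at every smaller scale. But so little mass cannot amplify the incoming wave, so the fast wave could not have been produced.

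Section 4 uses De Giorgi iteration, which was applied to scalar laws in [Si] and to bounded solutions with $\gamma=3$ in [Go]. Our nonlinear gain comes from Varadhan's interaction identity (see [GP]). The entropy $\xi|\xi|$ is from [LPT]. Barriers containing integrals of the solution appear in [T2].

Pointwise inequalities are understood almost everywhere. Unless stated otherwise, $C$ depends only on $n$ and $\gamma$.

## 2. Flows outside a small ball

Integration by parts gives
$$\langle sf(\xi)\rangle=\tfrac{\theta c}{1+\theta}\langle(1-s^2)f'(\xi)\rangle.\tag{2.1}$$
Hence, with a constant $C_0>0$,
$$\begin{gathered}S[1]=S[\xi^2]=0,\qquad |S[\psi]|\le d\theta R^2\langle|\psi'|\rangle,\\ S[\xi|\xi|]=-2S[\xi_-^2]=C_0c^3(1-u^2/c^2)_+^{\lambda+2}\ge0.\end{gathered}\tag{2.2}$$
We also have $\langle s^2\rangle=\theta/\gamma$ and
$$\langle\xi^2\rangle\asymp R^2,\qquad\langle v\xi^2\rangle=u(u^2+\theta c^2),\qquad\langle v\xi|\xi|\rangle\asymp R^3.\tag{2.3}$$
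For the last relation, note that $u\langle\xi|\xi|\rangle+\theta c\langle s\xi|\xi|\rangle$ is continuous, homogeneous of degree three, and positive when $R>0$.

We use the classical compactness theorem [Di, DCL, LPT, LPS], combined with Murat's lemma [Mu].

**Compactness theorem.** Let $(\rho_j,u_j)$ be locally uniformly bounded on an open subset of $\mathbb R^2$. Suppose that, for each smooth convex $\psi$, the sequence $\partial_t\eta_\psi+\partial_xq_\psi$ is the sum of a sequence precompact in $H^{-1}_{loc}$ and a locally bounded sequence of measures. Then a subsequence of $(\rho_j,\rho_ju_j)$ converges a.e.

Fix $a>0$. Call $\Psi(t,r,\xi)$ *admissible* if it is locally Lipschitz, convex in $\xi$, and its odd part in $\xi$ is nonincreasing in $\xi$ for $r$ near $a$.

A *wall flow* is a pair $(\rho,u)$ on $\{r>a\}$, bounded and of bounded support on bounded time intervals, such that for all admissible $\Psi$
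$$\frac d{dt}\int\tilde\rho\langle\Psi\rangle\,dr\le\int\tilde\rho\,\mathcal L\Psi\,dr,\qquad\mathcal L\Psi=\langle\Psi_t+v\Psi_r\rangle+\frac1rS[\Psi].\tag{2.4}$$
This is meant in distributions in $t$, including the initial data.

For a wall flow, $M=\int_a^r\tilde\rho$ is Lipschitz, with $M_r=\tilde\rho$ and $M_t=-\tilde\rho u$. Therefore
$$\mathcal L(\Phi(M)\Psi)=\Phi(M)\mathcal L\Psi+\Phi'(M)\,\theta c\tilde\rho\,\langle s\Psi\rangle.\tag{2.5}$$
Up to a change of $a$, wall flows are invariant under
$$(\rho,u)\mapsto(V^{-1/\theta}\rho,\,V^{-1}u)(\tau t,V\tau r).\tag{2.6}$$

**Lemma 3.** For compactly supported data with $R_0\le K$, a wall flow exists for $0\le t\le a/(4d\theta K)$.

*Proof.* Write $r=a+|x|$ and extend the data to $x\in\mathbb R$, with $\rho$ even and $u$ odd. Let $g=d\operatorname{sgn}(x)/r$, and let $g_\varepsilon$ be an odd mollification of $g$. For $U=(\rho,\rho u)$ solve
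$$U_t+(\rho u,\rho u^2+p)_x+g_\varepsilon uU=\varepsilon U_{xx},$$
with mollified data and with $\varepsilon$ added to the initial density. The local classical solution is unique, so it keeps the symmetry. The functions $f=c\pm u$ satisfy
$$f_t+(u\pm\theta c-2\varepsilon\rho_x/\rho)f_x-\varepsilon f_{xx}\le-\theta g_\varepsilon uc .$$
By the maximum principle, $R\le2K$ on the stated interval for small $\varepsilon$. The density solves a linear parabolic equation with bounded coefficients, so it has a positive lower bound by the Gaussian bounds of [Ar]. The classical solution therefore exists on the whole interval.

For smooth $\psi$,
$$\partial_t\eta_\psi+\partial_xq_\psi+g_\varepsilon u\rho\langle\psi+\theta cs\psi'\rangle=\varepsilon\partial_x^2\eta_\psi-\varepsilon\rho\langle\psi''(u_x^2+2su_xc_x+c_x^2)\rangle .$$
Taking $\psi=\xi^2$ bounds $\varepsilon\rho(u_x^2+c_x^2)$ in $L^1_{loc}$. Multiplying the mass equation by $\rho$ then gives $\varepsilon\rho_x^2=O(\varepsilon^{-1/2})$ in $L^1_{loc}$. Since $|\partial_x\eta_\psi|\lesssim|\rho_x|+\rho|u_x|$, we get $\varepsilon\partial_x\eta_\psi\to0$ in $L^2_{loc}$.

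The compactness theorem gives a bounded symmetric limit. For smooth convex $\psi$ it satisfies, with the initial data,
$$\partial_t\eta_\psi+\partial_xq_\psi+gu\rho\langle\psi+\theta cs\psi'\rangle\le0.$$
Its support is bounded because $u$ is bounded.

The weak form extends to locally Lipschitz $\Psi(t,x,\xi)$ that are convex in $\xi$. Indeed, a mollification of $\Psi$ is a superposition of products $\phi(t,x)\psi(\xi)$ with $\phi\ge0$ and $\psi$ convex, and its derivatives converge boundedly a.e.

If $\Psi(t,a,\cdot)$ is even, inserting $r^d\Psi(t,r,\xi\operatorname{sgn}x)$ gives (2.4). For general admissible $\Psi$, with even and odd parts $\Psi^e$ and $\Psi^o$, apply this to $\Psi^e+\chi(r)\Psi^o$, where $\chi$ rises from $0$ to $1$ on $[a,a+\delta]$. The extra term
$$\chi'\big(u\langle\Psi^o\rangle+\theta c\langle s\Psi^o\rangle\big)$$
is nonpositive. Let $\delta\to0$. ∎

Sections 3–5 concern wall flows. The constants in the lemmas do not depend on $a$.

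## 3. Comparison principles

Given a function $k(t,r)>0$, put
$$\ell=-z-k,\qquad \mathcal D=\partial_t+((1-\theta)c-k)\partial_r.$$
Constants in $O(\ell)$ may depend on the flow and on $k$. Since $u=c-k-\ell$, we have $\mathcal DM=-\theta c\tilde\rho+O(\ell)$.

**Lemma 4.** On a time interval, let $\phi\ge0$ be Lipschitz and let $k>0$ be Lipschitz on $\operatorname{supp}\phi$. Suppose that $z\ge-k$ on $\{\nabla\phi\ne0\}$, and initially on $\{\phi>0\}$. Suppose also that
$$\mathcal Dk\ge\frac{d\theta}rc(k-c)+O(\ell)\quad\text{on }\{\phi>0,\ \ell>0\}.\tag{3.1}$$
Then $z\ge-k$ on $\{\phi>0\}$.

*Proof.* Let $\psi=(-\xi-k)_+=(\ell-c(1+s))_+$. Where $\psi>0$ we have $v=(1-\theta)c-k+O(\ell)$ and $ucs=c(k-c)+O(\ell)$. Hence
$$\mathcal L\psi=\Big\langle\Big(-k_t-vk_r+\frac{d\theta}rucs\Big)1_{\psi>0}\Big\rangle+\frac{d\theta c}r\langle s\psi\rangle\le O(\ell)\langle1_{\psi>0}\rangle .$$
The weight $(1-s^2)^\lambda$ is doubling at $s=-1$, so $\ell\langle1_{\psi>0}\rangle\le C\langle\psi\rangle$. Apply (2.4) to $\phi\psi$ and use Gronwall's lemma. ∎

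Wall flows are bounded, so the initial condition is automatic if $k\to\infty$ uniformly at the initial time.

**Lemma 5 (inflow barriers).**

(a) If $R_0\le K$, then $z\ge-2K\max\{1,(d\theta KT/r)^\alpha\}$ for $t\le T$.

(b) Let $0<y_1<y_2$. Suppose that, for $t_1<t<t_2$, the set $\{M<y_2\}$ lies in $\{r\le L\}$ and $z\ge-K$ on $\{y_1<M<y_2\}$. Then $z\ge-K'r^{-\alpha}/(t-t_1)$ on $\{M<y_2\}$. Here $K'$ depends only on $n,\gamma,K,L,t_2-t_1$.

(c) There is $\Gamma=\Gamma(n,\gamma)$ with the following property. Let $L>a$ and $0<\delta\le1$. Suppose that, for $t_1<t<t_2$, we have $z\ge-K$ on $[L,2L]$ and $M(t,2L)\le y$. Then
$$z\ge-e^\delta\Big(K+\Gamma\Big(\frac y{\delta r^n}\Big)^\theta\Big)\qquad\text{for }r<2L,\quad t_1+\frac{3L}K<t<t_2.$$

*Proof.* Suppose $-rk_r/k=\alpha+\beta$, and put $x=c/k-1/(1+\sqrt\theta)$. Expanding the square gives
$$\mathcal Dk-\frac{d\theta}rc(k-c)=k_t+\frac{k^2}r\Big[d\theta x^2+\beta\big(\sqrt\theta-(1-\theta)x\big)\Big].\tag{3.2}$$

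(a) Take $\phi=1$, $L=d\theta KT$ and $k=K(1-\frac t{2T})^{-1}\max\{1,(L/r)^\alpha\}$. For $r<L$ use (3.2) with $\beta=0$. For $r>L$ use $k_t=k^2/(2KT)\ge d\theta k^2/(4r)$.

(b) Take $\phi=\Phi(M)$, where $\Phi$ falls from $1$ to $0$ on $[y_1,y_2]$, and take $k=K'r^{-\alpha}e^{-\varepsilon r/L}/(t-t_1)$. Then $\beta=\varepsilon r/L$. For small $\varepsilon(n,\gamma)$, the right side of (3.2) is at least
$$-\frac k{t-t_1}+\frac{\varepsilon\sqrt\theta}{2L}k^2.$$
For large $K'$ this is nonnegative, and $k\ge K$.

(c) Let $\phi(r)$ fall from $1$ to $0$ on $[L,2L]$, and take $k=G(k_1+b)$, where
$$G=e^{\delta(1-M/y)},\qquad k_1=\max\Big\{K,\frac{3L-r}{t-t_1}\Big\},\qquad b=\Gamma\Big(\frac y{\delta r^n}\Big)^\theta.$$
We have $\partial_tk_1=-k_1|\partial_rk_1|$ and $|\partial_rk_1|\le2k_1/r$. Therefore
$$\mathcal Dk_1\ge(b-c)|\partial_rk_1|,\qquad\mathcal Db\ge\frac{n\theta}rb(k-c),$$
$$\mathcal Dk=G(\mathcal Dk_1+\mathcal Db)+\frac{\theta ck}r\Big(\frac{\Gamma c}b\Big)^{1/\theta}+O(\ell).$$
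If $c\le b$, the term $\mathcal Db$ gives (3.1). If $c>b$, then
$$\mathcal Dk\ge(\theta\Gamma^{1/\theta}-2-n\theta)\frac{ck}r+O(\ell),$$
which gives (3.1) for large $\Gamma$. ∎

For a constant $k>0$ and a point $P=(t_1,r_1)$ with $r_1>a$, define the backward triangle
$$\Delta_k(P)=\{a\le r\le r_1,\ \ t_1-4(r_1-r)/k\le t\le t_1\}.$$

**Lemma 6 (outflow).** Let $(\eta,q)$ be the pair generated by $\psi=(\xi-k)_+$.

(a) Suppose $\phi\ge0$ is Lipschitz and $z\ge-k/2$ on $\{\phi>0\}$. Then $q\ge k\eta/4$ on that set, and
$$\frac d{dt}\int\phi\eta\,dr\le\int(\phi_t\eta+\phi_rq)\,dr.$$

(b) Let $\Delta_k(P)\subset\{t>0\}$, and let $\chi\ge0$ be Lipschitz with $\chi(P)>0$. Suppose that, in a neighbourhood of $\Delta_k(P)$, we have $z\ge-k/2$ on $\{\chi>0\}$ and $w\le k$ on $\{\nabla\chi\ne0\}$. Then $w\le k$ near $P$.

*Proof.* (a) Where $\phi\eta>0$ we have $w>k$, so $u\ge k/4$. Also $q\ge u\eta$ by (2.1). Apply (2.4) to $r^{-d}\phi\,(|\xi|-k)_+$, noting that $\xi\ge-k/2$ on $\{\phi>0\}$. The term without derivatives of $\phi$ is $-\frac dr\phi u\rho\langle\psi+\theta cs\psi'\rangle\le0$.

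(b) For small $\varepsilon$ take $\phi=\chi f_1f_2f_3$, where
$$f_1=(t_1+\varepsilon-t)_+,\quad f_2=(r_1+\varepsilon-r)_+,\quad f_3=\big(t-t_1+\varepsilon+4(r_1-r)/k\big)_+.$$
Each $f_i$ satisfies $\eta\,\partial_tf_i+q\,\partial_rf_i\le0$ on $\{\phi>0\}$. Integrating (a) in time gives $\iint_{t<t_1+\varepsilon}\chi f_2f_3\eta\le0$. ∎

Lemma 5(a), followed by Lemma 6(a) with $\phi=1$, bounds $R$ on $[0,T]$ in terms of $a,K,T$. We may therefore restart Lemma 3 at Lebesgue times, with steps bounded below on bounded intervals. Thus **wall flows exist globally** for bounded, compactly supported data.

## 4. The interior of a mass layer is bounded

A *layer* is a set
$$\Lambda=\{t_1<t<t_1+\tau,\ \ y<M(t,r)<y+\mu\},\qquad y,\mu>0.$$
Its *middle third* is the part where $y+\mu/3<M<y+2\mu/3$.

**Proposition 7.** Suppose that $r\le V\tau$ and $(\mu/r^n)^\theta\le V$ on $\Lambda$, and that
$$\iint_\Lambda\tilde\rho^2c^2\,dr\,dt\le\mu^2V.$$
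Then $(t-t_1)R\le CV\tau$ on the middle third of $\Lambda$.

We first recall the interaction estimate. For $i=1,2$, let $A_i\ge0$ and $B_i$ be bounded and compactly supported in $\mathbb R^2$. Suppose $\partial_tA_i+\partial_rB_i\le G$, with $0\le G\in L^1$. Then
$$\Big|\iint(A_1B_2-A_2B_1)\Big|\le4\|G\|_1^2.\tag{4.1}$$
To see this, mollify. The divergences have integral zero, so their $L^1$ norms are at most $2\|G\|_1$. Also $\int A_i\,dr\le\|G\|_1$. Now differentiate $\iint_{r<r'}A_1(t,r)A_2(t,r')\,dr\,dr'$ in $t$ and integrate over $\mathbb R$.

*Proof of Proposition 7.* By (2.6), assume $t_1=0$ and $V=\tau=1$. Put
$$b=(\mu/r^n)^\theta,\qquad\hat u=t(u+b)-r,\qquad\hat c=tc,\qquad\zeta=t(\xi+b)-r=\hat u+\hat cs.$$
On $\Lambda$ we have $t,r,b\le1$. For a large constant $k$ define
$$k_j=(2-2^{-j})k,\qquad I_j=\big\{m:|m-y-\tfrac\mu2|<\mu(\tfrac16+\tfrac132^{-j})\big\},$$
$$E_j=\{0<t<1,\ M\in I_j,\ |\hat u|+\hat c>k_j\},\qquad Y_j=\iint_{E_j}t\tilde\rho^2c^2.$$
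Then $Y_0\le\mu^2$. It suffices to show that $Y_j\to0$.

Fix $j$ and let $h=(k_{j+1}-k_j)/3$. Let $F$ vanish on $(-\infty,0]$ and satisfy $F'(x)=\min\{x/h,1\}$ for $x>0$. Choose $0\le\Phi\le1$, equal to $1$ on $I_{j+1}$ and to $0$ outside $I_j$, with $|\Phi'|\le C2^j/\mu$.

**Step 1: entropy production.** Let $\psi=F(\sigma\zeta-k')$, where $\sigma=\pm1$ and $k'\in\{k_j,k_j+h\}$. Since $rb'=-n\theta b$,
$$r\mathcal L\psi=\sigma b\langle F'(r-n\theta tv)\rangle+\sigma c\big((1-\theta)r-d\theta tu\big)\langle sF'\rangle+d\theta c\langle sF\rangle.\tag{4.2}$$
By (2.1), $|\langle sF\rangle|\le\hat c\langle F'\rangle$. Where $F'\ne0$, the quantity $X=\sigma t\xi$ satisfies
$$X\ge k-1,\qquad\sigma tv\ge X-C\hat c,\qquad t|u|\le X+\hat c.$$

Suppose first that $c\le b$. Then $\hat c\le1$. Since $n-d=1$, (4.2) gives
$$r\mathcal L\psi\le b\langle F'(C-\theta X)\rangle\le0$$
for large $k$.

Suppose next that $c>b$, that is, $1/r<\tilde\rho/\mu$. The first and third terms of (4.2) are at most $Cc\hat c$. In the second term, $|\langle sF'\rangle|\le\min\{1,\hat c/h\}$. This average vanishes unless $|\zeta|\le2k$ for some $s$, and in that case $t|u|\le2k+1+\hat c$. So the second term is at most $C2^jc\hat c$.

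Now set $A=\Phi(M)\tilde\rho\langle\psi\rangle$ and $B=\Phi(M)\tilde\rho\langle v\psi\rangle$. The two cases, together with (2.4) and (2.5), give
$$\partial_tA+\partial_rB\le G:=C2^j\mu^{-1}t\tilde\rho^2c^21_{E_j}.\tag{4.3}$$
The fields $A,B$ vanish near the wall. They also vanish for small $t$, because the flow is bounded and $r\le1<k$. Since $A\ge0$, extending them by zero for $t>1$ preserves (4.3).

**Step 2: interaction.** Fix $\sigma$. Let $(A_1,B_1)$ and $(A_2,B_2)$ correspond to $k'=k_j$ and $k'=k_j+h$. Write $x=\sigma\zeta(s)-k_j$ and $x'=\sigma\zeta(s')-k_j$. Averaging in both $s$ and $s'$,
$$\sigma(A_1B_2-A_2B_1)=\frac\theta2\Phi^2\tilde\rho^2c\,\Big\langle\!\Big\langle\sigma(s'-s)\big[F(x)F(x'-h)-F(x-h)F(x')\big]\Big\rangle\!\Big\rangle .$$
Because $F$ is log-concave, the square bracket vanishes or has the sign of $x'-x=\sigma\hat c(s'-s)$. The integrand is therefore nonnegative. When $x,x'\ge2h$, the bracket equals $h(x'-x)$.

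At a point of $E_{j+1}$, choose $\sigma$ with $\sigma\hat u=|\hat u|$, and let $\delta=h/(2k)=2^{-j}/12$. If $\sigma s\ge1-\delta$, then
$$\sigma\zeta\ge(1-\delta)k_{j+1}\ge k_j+2h.$$
Restricting both averages to such $s$ and $s'$ gives
$$\sigma(A_1B_2-A_2B_1)\ge C^{-1}h\,\delta^{2\lambda+4}\,t\tilde\rho^2c^2 .$$

Sum over $\sigma$ and use (4.1) and (4.3). For $Z_j=Y_j/(k\mu^2)$ we obtain
$$Z_{j+1}\le C^{j+1}Z_j^2,\qquad Z_0\le1/k,$$
with $C$ independent of $k$. For large $k$ this forces $Z_j\to0$. ∎

The next lemma is used to verify the hypotheses of Proposition 7.

**Lemma 8.** Suppose $\Lambda\subset\{r\le L\}$ and $\int_a^{2L}\tilde\rho(1+R^2)\,dr\le B$ for $t_1<t<t_1+\tau$. Then
$$\iint_\Lambda\tilde\rho^2c^2\le C\mu B(1+\tau/L).$$
At these times, $r^n\ge y(y/B)^{1/(\gamma-1)}$ wherever $M\ge y$ and $r\le2L$.

*Proof.* Let $\Phi$ rise linearly from $0$ to $1$ on $[y,y+\mu]$, and let $\chi$ fall linearly from $1$ to $0$ on $[L,2L]$. Both $\pm\Phi(M)\chi(r)\xi$ are admissible, so (2.4) is an equality.

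By (2.5), the term containing $\Phi'$ is $\frac{\theta^2}{\gamma\mu}\iint_\Lambda\tilde\rho^2c^2$. The source $S[\xi]$ is nonnegative. The remaining terms are bounded by $CB(1+\tau/L)$.

The last claim follows from Hölder's inequality, which gives $M\le B^{1/\gamma}r^{n(1-1/\gamma)}$. ∎

## 5. Inflow controls outflow

**Lemma 9.** Let $L>a$. Suppose that, for $t_1<t<t_2$, we have $z\ge-2$ on $[L,2L]$ and $M(t,2L)\le y$. Then, for $t_1+L<t<t_2$,
$$\int_a^L\tilde\rho R^2\,dr\le Cy,\qquad\int_{t_1+L}^{t}\int_a^L\tilde\rho R^3\le Cy\,(t-t_1).$$

*Proof.* Let $\phi$ fall linearly from $1$ to $0$ on $[L,2L]$, and take
$$\Psi=\phi(r)\big(\xi^2-\varepsilon(r/L)\xi|\xi|\big).$$
If $z\ge-2$ and $R\ge6$, then $u\ge R/3$. So for small $\varepsilon(\gamma)$, (2.3) gives $\langle v(\xi^2-\varepsilon(r/L)\xi|\xi|)\rangle\ge-C$ on $[L,2L]$.

By (2.2)–(2.4), the quantity $H=\int\tilde\rho\langle\Psi\rangle\asymp\int\phi\tilde\rho R^2$ satisfies
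$$LH'\le Cy-C^{-1}\int\phi\tilde\rho R^3\le Cy-C^{-1}y^{-1/2}H^{3/2}.$$
The last step is Hölder's inequality. Comparison with an ODE gives $H\le Cy(1+L^2/(t-t_1)^2)$. Integrating the first inequality gives the second claim. ∎

**Proposition 10.** There are $\varepsilon_0,k>0$, depending only on $n$ and $\gamma$, with the following property. Let $r_0>a$ and $t_0>8r_0/K$. Suppose that, for $|t-t_0|\le8r_0/K$,
$$z\ge-K\ \text{ on }[r_0,2r_0],\qquad M(t,2r_0)\le\varepsilon_0r_0^nK^{1/\theta}.$$
Then $w\le kK$ near $(t_0,r_0)$.

*Proof.* By scaling, assume $r_0=K=1$. Set
$$r_j=100^{-j},\qquad y_j=y_0r_j^{2n},\qquad\delta_j=2^{-j-3},$$
$$K_0=1,\qquad K_{j+1}=e^{\delta_j}\Big(K_j+\Gamma\Big(\frac{y_j}{\delta_jr_{j+1}^n}\Big)^\theta\Big).$$
The added terms are summable and $\sum\delta_j=1/4$. We fix $y_0$ so small that $K_j\le2$ for all $j$. We shall choose $\varepsilon_0\le y_0$ next, and $k\ge400$ last. No constant $C$ below depends on $k$.

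Let $\Sigma$ be the set of points of $\{r>a\}$ that have no neighbourhood on which $w\le k$. Suppose that $(t_0,1)\in\Sigma$. We construct times $t_j$, with $0\le t_j-t_{j+1}\le4r_j/k$, such that the following holds with $I_j=[t_j-8r_j,\,t_j+8r_j]$:
$$P_j=(t_j,r_j)\in\Sigma,\qquad z\ge-K_j\ \text{ on }I_j\times[r_j,2],\qquad M(t,2r_j)\le y_j\ \text{ on }I_j.\tag{$H_j$}$$
Since $r_j\le a$ eventually, this is a contradiction. Statement $(H_0)$ holds by assumption. Assume $(H_0),\dots,(H_j)$, and put $I_j'=[t_j-5r_j,\,t_j+8r_j]$.

**Step 1: the next point.** Lemma 5(c) gives
$$z\ge-K_{j+1}\ge-2\quad\text{on }I_j'\times[r_{j+1},2].\tag{5.1}$$
If $r_{j+1}\le a$, Lemma 6(b) with $\chi=1$ contradicts $P_j\in\Sigma$. So $r_{j+1}>a$.

The compact segment $\Delta_k(P_j)\cap\{r=r_{j+1}\}$ must meet $\Sigma$. Otherwise $w\le k$ near this segment, and Lemma 6(b), with $\chi(r)$ rising just to the right of $r_{j+1}$, gives the same contradiction. Let $P_{j+1}$ be a point of $\Sigma$ on the segment. Then
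$$I_{j+1}\subset[t_j-9r_{j+1},\,t_j+8r_{j+1}]\subset I_j'.$$

Only the mass bound in $(H_{j+1})$ remains. Write $y=y_{j+1}$, and suppose that $M(t',2r_{j+1})>y$ for some $t'\in I_{j+1}$. By (5.1), $M$ is nonincreasing along the lines $\dot r=-2$ in the region of (5.1). Following such a line backwards gives
$$M(t_*,r_j/2)>y,\qquad t_*=t_j-r_j/8.\tag{5.2}$$
Put $J=[t_*,\,t_j+r_j]\subset I_j'$.

**Step 2: this mass stays near the centre during $J$.** Let $\Phi$ fall linearly from $1$ to $0$ on $[y/2,y]$. Let $\chi$ be piecewise linear, equal to $1$ on $[r_j,1]$ and to $0$ outside $[r_j/2,2]$. Put
$$\psi=(|\xi|-2)_+^2,\qquad H=\int\Phi(M)\chi\tilde\rho\langle\psi\rangle\,dr.$$
By (5.2), $H=0$ near $t_*$.

On $\operatorname{supp}\chi$ we have $z\ge-2$, so $\langle s\psi\rangle\ge0$ and $\langle v\psi\rangle\ge0$. Thus the terms in (2.4) coming from $\Phi'$ and from the decreasing part of $\chi$ are nonpositive. Since $\xi^2-\psi$ is Lipschitz, (2.2) gives $|S[\psi]|\le CR^2\le C(1+\langle\psi\rangle)$. Hence
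$$r_jH'\le C(H+y)+C\int_a^{r_j}\tilde\rho R^3\,dr.$$
Lemma 9 with $L=r_j$ and Gronwall's lemma give $H\le Cy$ on $J$. Using Lemma 9 again for $r<r_j$, we get
$$\int_a^1\Phi(M)\tilde\rho(1+R^2)\,dr\le Cy\quad\text{on }J.$$

Let $X=\int\Phi(M)\min\{r,1\}\tilde\rho\,dr$. Then $X(t_*)\le yr_j$ and $X'=\int_a^1\Phi(M)\tilde\rho u\,dr\le Cy$. So $X\le Cyr_j$ on $J$. On the other hand, $M(t,r)<y/4$ with $r\le1$ implies $X(t)\ge ry/4$. There is therefore $C_1=C_1(n,\gamma)\ge1$ such that
$$M(t,r)\ge y/4\quad\text{for }t\in J,\quad C_1r_j\le r\le1.\tag{5.3}$$

**Step 3: this mass blocks the wave.** Fix $N$ with $100^N\ge4C_1$, and set $\varepsilon_0=y_N$. By (5.2), $y_{j+1}<\varepsilon_0$, so $i=j-N\ge0$. By (5.3), the layer
$$\Lambda=\{t\in\operatorname{int}J,\ \ y/8<M<y/4\}$$
lies in $\{r\le r_i/2\}$.

Since $J\subset I_i'$, statement $(H_i)$ and Lemma 9 give $\int_a^{r_i}\tilde\rho(1+R^2)\le Cy_i\le Cy$ on $J$. Lemma 8 now gives
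$$\iint_\Lambda\tilde\rho^2c^2\le Cy^2,\qquad y/r^n\le C\ \text{ on }\{t\in J,\ M\ge y/8,\ r\le r_i\}.\tag{5.4}$$
By Proposition 7, $R\le C$ on the middle third of $\Lambda$ for $|t-t_j|<r_j/16$.

We also have $z\ge-C$ on $\{t\in J,\ M\ge y/8,\ r\le2\}$. For $r\ge r_j$ this is (5.1). For $r<r_j$ it follows from (5.4) and Lemma 5(c) with $L=r_j$ and $\delta=1$.

The triangle $\Delta_k(P_i)$ lies in $\{|t-t_j|\le8r_i/k\}$. Choose $k$ so large that $8r_i/k<r_j/16$ and that $k/2$ exceeds the two constants just obtained. This choice depends only on $n$ and $\gamma$.

Apply Lemma 6(b), with $\chi$ a function of $M$ that rises from $0$ to $1$ across the middle third of $\Lambda$. By (5.3), $\chi(P_i)=1$. We obtain $P_i\notin\Sigma$, contrary to $(H_i)$. Hence $(H_{j+1})$ holds, and the induction is complete. ∎

**Corollary 11.** Let $r_0>a$ and $t_0>r_0/K$. If $z\ge-K(r_0/r)^\alpha$ for $|t-t_0|\le r_0/K$ and $r\le2r_0$, then $R\le CK$ near $(t_0,r_0)$.

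*Proof.* Assume $r_0=K=1$, and let $b=2^{\alpha+2}r^{-\alpha}$. Since $u\ge c-b$,
$$M_t+bM_r\le(2b-c)\tilde\rho\le2b\,(2b)^{1/\theta}r^d.$$
The curves $\dot r=b$ run from the wall, where $M=0$, to $r=2$ in time at most $1/2$. Thus, for $|t-t_0|\le1/2$,
$$M(t,2)\le2\int_0^2(2b)^{1/\theta}r^d\,dr\le C,$$
because $\alpha/\theta<n$. Apply Proposition 10 with a large constant in place of $K$, and recall that $R=\max\{w,-z\}$. ∎

## 6. Proof of Theorem 1

Let $(\rho_j,u_j)$ be a global wall flow with $a=1/j$ and data $(\rho_0,u_0)1_{\{1/j<r<j,\ R_0\le j\}}$. Extend it by zero to $r<a$. In Steps 1–3 we omit the index $j$.

### Step 1. Bounded data

Suppose $R_0\le K$. If $r_0\le Kt_0$, Lemma 5(a) with $T=2t_0$ verifies the hypothesis of Corollary 11, with $CK(Kt_0/r_0)^\alpha$ in place of $K$. This proves (1.4) for $r\le Kt$.

On $\{r\ge Kt/2\}$, Lemma 5(a) gives $z\ge-CK$. Apply Lemma 6(a) with $k=CK$ and $\phi=\chi(r/(Kt))$, where $\chi$ rises from $0$ to $1$ on $[1/2,1]$. The entropy vanishes initially and on $\{\nabla\phi\neq0\}$. So $w\le CK$ for $r\ge Kt$, and (1.4) holds uniformly in $j$.

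From now on, constants may also depend on the data and on the region considered, but not on $j$.

### Step 2. Integral bounds

Fix $T>0$ and $L>1+16d\theta KT$. Let $k=K(1+t/T)$, and let $\omega(r)$ fall linearly from $1$ to $0$ on $[L,2L]$. The function
$$\Psi=\Big(1-\tfrac12\min\{r/L,1\}\operatorname{sgn}\xi\Big)\Big(\omega\xi^2+(1-\omega)(|\xi|-k)_+^2\Big)$$
is admissible. Put $\mathcal E=\int\tilde\rho\langle\Psi\rangle\,dr$. Its initial value is at most the value $\mathcal E_0$ for the untruncated data, which is finite by (1.3). Note that $R^2\le C\langle\Psi\rangle$ wherever $R\ge2k$.

For $r<L$, (2.2) and (2.3) give $\mathcal L\Psi\le-R^3/C$.

For $r>L$, write $\Psi=\xi^2-\frac12\xi|\xi|+f$. Then $|f_\xi|\le C$, $|f_r|\le C|\xi|$ and $f_t\le0$, so $\mathcal L\Psi\le CR^2$. There are three cases.

- Where $R\ge2k$, we get $\mathcal L\Psi\le C\langle\Psi\rangle$.
- The set $\{R<2k,\ r<2L\}$ contributes a bounded amount to (2.4).
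- Where $R<2k$ and $r>2L$, (2.2) gives $\mathcal L\Psi\le(-K/T+16d\theta K^2/L)\langle|\Psi_\xi|\rangle\le0$.

Gronwall's lemma gives, for $t\le T$,
$$\mathcal E(t)\le\mathcal E_0+Ct,\qquad\int_0^L\tilde\rho(1+R^2)\,dr+\int_0^T\!\!\int_0^L\tilde\rho R^3\le C.\tag{6.1}$$
Taking $\pm M\chi(r)\xi$ in (2.4), with $\chi\in C_c^\infty(0,\infty)$, then bounds $\rho^{\gamma+1}$ in $L^1_{loc}(\{r>0\})$, as in Lemma 8.

Next, let $y<y'<y''<M_\infty$, and let $\Phi$ fall from $1$ to $0$ on $[y',y'']$. For large $j$, the moment $X=\int\Phi(M)r\tilde\rho\,dr$ is initially bounded, and $X'\le C(y''+\mathcal E)$. If $M(t,r)<y$, then $X(t)\ge(y'-y)r$. So there is $L_y$ such that
$$M(t,L_y)\ge y\quad\text{for }t\le T\text{ and all large }j.\tag{6.2}$$

By (6.1), the functions $M_j$ are locally uniformly Hölder in $r$, and Lipschitz in $t$ with values in $L^1_{loc}$. Along a subsequence they converge locally uniformly to a continuous function $\overline M$. By (6.2), $\overline M(t,\infty)=M_\infty$. Define $\Omega$ using $\overline M$.

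### Step 3. Pointwise bounds in $\Omega$

Let $(t_0,r_0)\in\Omega$, and choose $y,\mu$ with $\overline M(t_0,r_0)<y<y+\mu<M_\infty$. By (6.1), (6.2) and Lemma 8, the layer $\{0<t<2t_0,\ y<M<y+\mu\}$ satisfies the hypotheses of Proposition 7, with $V$ independent of large $j$. Thus $R\le C$ on its middle third for $t\ge t_0/4$.

Lemma 5(b) gives $z\ge-Cr^{-\alpha}$ on $\{t_0/2<t<2t_0,\ M\le y\}$. For some $\varepsilon>0$ and all large $j$, this set contains
$$\{|t-t_0|\le2\varepsilon,\ \ r\le r_0+2\varepsilon\}.$$

Enlarge $C$ so that the time windows in Corollary 11 have half-length at most $\varepsilon$. That corollary gives $R\le Cr^{-\alpha}$ for $r\le\varepsilon$ and $|t-t_0|\le\varepsilon$.

Finally apply Lemma 6(b), with $k$ large and $\chi(r)$ rising on $[\varepsilon/2,\varepsilon]$. It bounds $w$ for $\varepsilon\le r\le r_0+\varepsilon$ and $|t-t_0|\le\varepsilon/2$. Hence, on each compact $Q\subset\Omega$,
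$$R_j\le C_Qr^{-\alpha}\quad\text{for all large }j.\tag{6.3}$$

### Step 4. Passage to the limit

In $\Omega\cap\{r>0\}$ the flows are locally uniformly bounded. For convex $\psi$, the distributions $\partial_t\eta_\psi+\partial_rq_\psi$ are locally bounded above there, and hence locally bounded as measures. The compactness theorem applies.

If $t>0$ and $(t,r)\notin\Omega$, then $\int_r^\infty\tilde\rho_j\le M_\infty-M_j(t,r)\to0$. Along a subsequence, therefore, $\rho_j\to\rho$ a.e. and $u_j\to u$ a.e. on $\{\rho>0\}$, with $\rho=0$ outside $\Omega$.

For every continuous $f$ with $|f|\le C(1+R^2)$,
$$\tilde\rho_jf(c_j,u_j)\to\tilde\rho f(c,u)\quad\text{in }L^1_{loc}([0,\infty)^2).\tag{6.4}$$
On $\{\rho=0\}$ this follows from (6.1) and Hölder's inequality. On $\{\rho>0\}$ it follows from Vitali's theorem, since $\rho R^2\le N^{2+1/\theta}+\rho R^3/N$ for every $N>0$.

Thus $\overline M$ is the mass function of the limit. Statements (i) and (ii) follow from Step 1 and (6.3). The bounds of Step 2 pass to the limit by Fatou's lemma.

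By (6.4), the mass equation holds for Lipschitz test functions up to $r=0$, and (1.2) holds in $r>0$ for Lipschitz convex $\psi$. Both hold with the initial data. In particular the momentum equation holds in $r>0$.

The momentum equation extends to Lipschitz test functions $\phi$ with $\phi(t,0)=0$. Indeed, cutting off near $r=0$ keeps $\phi_r$ and $\phi/r$ bounded, and $\tilde\rho R^2$ is locally integrable. Averaging test functions over spheres now gives (1.1) in $\mathbb R^n$.

If $\psi$ is convex with at most quadratic growth, replace it by its tangent lines outside $[-N,N]$ and let $N\to\infty$. Since $\tilde\rho R^3\in L^1_{loc}$, dominated convergence gives (1.2) for $\psi$.

### Step 5. The energy inequality at the origin

Let $\phi\ge0$ be Lipschitz and compactly supported in $\Omega$. Use $\phi(t,\max\{r,\varepsilon\})\,\xi^2$ in (2.4). The flux term is supported where (6.3) gives uniform bounds, so we may let $j\to\infty$. Then let $\varepsilon\to0$, using $\tilde\rho R^3\in L^1_{loc}$. Together with Step 4, this proves (1.5) for test functions that vanish near $(t,r)=(0,0)$.

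To treat this point, note that $(\rho,\rho u)(t)$ converges weakly to the data as $t\to0$. The density of $\mathcal E$ is convex in $(\rho,\rho u)$ [LPT]. Combine $\mathcal E(t)\le\mathcal E_0+Ct$ with weak lower semicontinuity on $\{\varepsilon<r<1/\varepsilon\}$. This gives
$$\lim_{\varepsilon\to0}\ \operatorname*{ess\,lim\,sup}_{t\to0}\int_0^\varepsilon\tilde\rho R^2\,dr=0.\tag{6.5}$$

Now multiply an arbitrary nonnegative test function by $1-\chi(r/\varepsilon)\chi(t/\delta)$, where the cutoff $\chi$ equals $1$ near $0$ and vanishes on $[1,\infty)$. Let $\delta\to0$ and then $\varepsilon\to0$. The flux error vanishes by integrability of $\tilde\rho R^3$, and the other error vanishes by (6.5). This proves (1.5).

### Step 6. Total energy

Suppose the initial energy is finite. The total energy is at most its initial value, by (2.4) with $\Psi=\xi^2$ and Fatou's lemma. For monotonicity we must exclude inflow from infinity.

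Take $\Psi=\omega\,\xi_-^2$ with $\omega=\min\{1,r/L\}^\varepsilon$. Then
$$\mathcal L\Psi=\frac\omega r\Big(\varepsilon1_{r<L}\langle v\xi_-^2\rangle+S[\xi_-^2]\Big).$$
If $u\le0$, (2.3) gives $\langle v\xi_-^2\rangle\le-R^3/C$. If $u>0$, then by (2.1) and (2.2),
$$\langle v\xi_-^2\rangle\le u\langle\xi_-^2\rangle\le Cc^3(1-u/c)_+^{\lambda+3}\le-CS[\xi_-^2].$$
For small fixed $\varepsilon$, (2.4) and Fatou's lemma therefore give
$$\frac1L\int_0^T\!\!\int_{L/2}^L\tilde\rho R^31_{u<0}\le C\int\omega\tilde\rho_0R_0^2\,dr\longrightarrow0\qquad(L\to\infty).$$
Test (1.5) with a radial cutoff that decreases on $[L/2,L]$, and let $L\to\infty$. This shows that the total energy is essentially nonincreasing, and completes the proof of Theorem 1. ∎
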